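\documentclass[11pt]{amsart}

\usepackage{amssymb,enumerate}
\usepackage[utf8]{inputenc}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Qthree}{\mathbf{Q}^3}
\newcommand{\Null}{\mathcal{N}}
\newcommand{\Will}{\mathcal{W}}
\newcommand{\Bry}{\mathcal{B}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Or}{O}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Div}{div}
\renewcommand{\Re}{\operatorname{Re}}

\theoremstyle{plain}
\newtheorem{The}{Theorem}
\newtheorem*{The*}{Theorem}
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Cor}[The]{Corollary}
\theoremstyle{definition}
\newtheorem*{Def}{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[The]{Remark}

\numberwithin{equation}{section}

\begin{document}

\title[Moduli of Willmore Spheres and Bryant Spheres]{The Moduli Spaces of
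Willmore Spheres and of Bryant Spheres with Smooth Ends}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
  Willmore spheres in $S^3$ and Bryant spheres with smooth ends both arise
  from rational null immersions into the complex 3--quadric. We classify these
  immersions in every degree $d$. They form a connected complex manifold, and
  those with a given umbilic divisor are counted by invariant tensors of
  $\SO(5)$. We deduce that the Willmore energy of immersed spheres is a
  Morse--Bott function with exactly one critical manifold on each critical
  level $4\pi d>4\pi$, and we determine all branched limits of Willmore
  spheres. The Bryant spheres with smooth ends of a given energy form a
  connected manifold as well. Apart from the horosphere, one with ends of
  orders $n_1,\dots,n_k$ exists if and only if either $d=\sum n_i$ is even,
  $d\geq4$, and $\max n_i\leq d/2$, or $d$ is odd, $d\geq 9$, and
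  $\max n_i\leq(d-3)/2$.
\end{abstract}

\maketitle

\section{Introduction}

Bryant \cite{Br84} proved that every Willmore sphere in $S^3$ is a
compactified Euclidean minimal surface with planar ends. Its Willmore energy is
$4\pi d$, where $d$ is the number of ends. In \cite{Br88} he reduced the
classification of these spheres to that of rational null immersions of degree
$d$ into the quadric $\Qthree\subset\CP^4$. Bohle and Peters \cite{BP} found
that the same curves govern the Bryant spheres with smooth ends, that is, the
spheres of mean curvature one in hyperbolic space that close up smoothly at
the ideal boundary.

The curves themselves have been classified only in low degree. Bryant
described those of degree $4$ and $6$ and showed that the degrees $2,3,5,7$ do
not occur, see \cite{Br88,Br19} and the spinorial treatment of Kusner and
Schmitt \cite{KS}. In the remaining degrees examples are known
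\cite{PX,He}. To our knowledge it has been open for general $d$ whether the
moduli space is connected, whether it is smooth, and what its dimension is.
This paper answers these questions.

A null immersion of degree $d\geq4$ has an umbilic divisor of degree $d-4$. We
show that, up to automorphisms of $\Qthree$, the number of null immersions with
a given general umbilic divisor is
\[
  \dim\big((\C^5)^{\otimes(d-4)}\big)^{\SO(5,\C)}
  =1,\,0,\,1,\,0,\,3,\,1,\,15,\,15,\,105,\dots
\]
for $d=4,5,6,\dots$, and we decide for every divisor whether it occurs. The
gaps at $5$ and $7$ thus reflect the absence of invariant tensors of order $1$
and $3$, while the curves of degree $9$ correspond to the determinant. The
count is obtained by viewing null curves as opers without monodromy and
applying the description of the spectrum of the Gaudin model due to Feigin,
Frenkel, Reshetikhin, and Rybnikov \cite{FFR,Fr,FFRy,Ry}. Closely related
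counts for spaces of polynomials are due to Mukhin, Tarasov, and Varchenko
\cite{MTV} and, in the self--dual case, to Lu, Mukhin, and Varchenko
\cite{LMV}. What we add at this step is the translation into surface theory.

Our main result is that the null immersions of a given degree form a
\emph{connected complex manifold} (Theorems~\ref{T:smooth}
and~\ref{T:connected}). The idea behind connectedness is that a component
would define a spectral projection of the Gaudin model which is rational in the
umbilic points and bounded when these are real. Such a projection is constant,
and classical invariant theory forces it to be trivial.

It follows that any two Willmore spheres of energy $4\pi d>4\pi$ can be joined
through Willmore spheres. We also prove that every Jacobi field of such a
sphere is integrable (Theorem~\ref{T:willmore}). Rivi\`ere
\cite[Open Problem~7]{Ri} proposed to use the Willmore energy as a kind of
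Morse function on the space of immersed spheres, and Hirsch, Kusner, and
M\"ader-Baumdicker \cite{HKM} showed that the index on the level $4\pi d$ is
$d-3$. Our result completes the description of the immersed critical points:
modulo reparametrization, each such level carries one non--degenerate critical
manifold, of dimension $2d+6$. These manifolds are not compact modulo M\"obius
transformations, as Marque \cite{Ma} showed by an example that develops a
branch point of multiplicity three. We prove that every non--planar rational
minimal surface without flux whose branch points and ends have odd multiplicity
is a limit of Willmore spheres, and that there are no other limits except
totally umbilic ones (Theorem~\ref{T:limits}).

Unlike a planar end, a smooth Bryant end has an order, the pole order of its
Bryant representation. In \cite{BP} the possible values of the \emph{sum} of
the orders are determined. In the last section we determine the possible
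collections of orders and show that the ends may be placed at general points of
the sphere (Theorem~\ref{T:ends}).

\section{Rational Null Curves}\label{sec:null}

In this section we introduce the umbilic divisor and show that deformations of
rational null immersions are unobstructed.

Let $\ip{\,}{}$ be a non--degenerate symmetric form on $\C^5$ and
$\Qthree\subset\CP^4$ its quadric. A holomorphic map
$\Phi=[\varphi]\colon\CP^1\to\Qthree$ is \emph{null} if
$\ip{\varphi'}{\varphi'}=0$. We call a null curve \emph{full} if its image is
not contained in a line. Differentiation gives
\begin{equation}\label{eq:gram}
  \ip{\varphi^{(i)}}{\varphi^{(j)}}=
  \begin{cases}0&\text{if }i+j\leq3,\\
    (-1)^i\ip{\varphi''}{\varphi''}&\text{if }i+j=4.\end{cases}
\end{equation}
Let $\Phi$ be full of degree $d$, let $L=\Phi^*\mathcal O(1)$, and let $K$ be
the canonical bundle of $\CP^1$. Denote by $E_1\subset E_2$ the holomorphic
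subbundles of the trivial bundle $\C^5$ that are generically spanned by
$\varphi$ and by $\varphi,\varphi'$. Put $E_3=E_2^\perp$ and $E_4=E_1^\perp$.
By \eqref{eq:gram} differentiation induces homomorphisms
\[
  \delta_1\colon E_1\to K\otimes E_2/E_1,\qquad
  \delta_2\colon E_2/E_1\to K\otimes E_3/E_2.
\]
Fullness means that neither vanishes identically.

\begin{Def}
  We call $B=\Div\delta_1$ the \emph{branch divisor} and $U=\Div\delta_2$ the
  \emph{umbilic divisor} of $\Phi$. We write $\Null_d$ for the set of full null
  curves of degree $d$ that are immersions, i.e., that satisfy $B=0$.
\end{Def}

The line bundle $E_3/E_2$ carries a non--degenerate form and is therefore
trivial. Hence $\delta_2\delta_1$ is a section of $LK^2$, and
\begin{equation}\label{eq:pluecker}
  \deg(B+U)=d-4,\qquad \Div\ip{\varphi''}{\varphi''}=2(B+U)
\end{equation}
for local lifts $\varphi$ without zeros. In particular
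$\ip{\varphi''}{\varphi''}\not\equiv0$. By \eqref{eq:gram} a full curve thus
lies in no hyperplane, so the 10--dimensional group $\SO(5,\C)$ acts freely on
full curves. A null immersion that is not full parametrizes a line and has
degree one.

We regard $\Null_d$ as a locally closed subset of the projective space of
$\C^5$--valued polynomials of degree at most $d$. Compactness of this
projective space gives the following criterion.
\begin{equation}\label{eq:germ}
  \parbox{0.8\textwidth}{If $\Phi_j,\Phi\in\Null_d$ and $\Phi_j\to\Phi$ on some
  disc, then $\Phi_j\to\Phi$ in $\Null_d$.}
\end{equation}
Indeed, every accumulation point represents the map $\Phi$, and a map of degree
$d$ has only one such representative.

\begin{The}\label{T:smooth}
  If $\Null_d$ is not empty, it is a complex manifold of dimension $d+6$. Its
  tangent space at $\Phi$ consists of all holomorphic sections of
  $\Phi^*T\Qthree$ that satisfy the linearized null condition.
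\end{The}

\begin{proof}
  For an immersion, the successive quotients of the filtration
  $L\otimes E_1\subset\dots\subset L\otimes E_4$ are
  $\mathcal O$, $K^{-1}$, $L$, $L^2K$. All of them have vanishing $H^1$, so
  their holomorphic sections lift. Since $\Phi^*T\Qthree=L\otimes E_4/E_1$, the
  space of all maps of degree $d$ into $\Qthree$ is smooth of dimension $3d+3$
  at $\Phi$. In it, $\Null_d$ is locally cut out by the vanishing of
  \[
    \ip{\varphi'}{\varphi'}dz^2\in H^0(L^2K^2)\cong\C^{2d-3}.
  \]
  It suffices to show that the linearization
  \[
    \ell\colon H^0(L\otimes E_4)\to H^0(L^2K^2),\qquad
    \ell(\psi)=\ip{\varphi'}{\psi'}=\ip{\varphi'}{\psi}'-\ip{\varphi''}{\psi},
  \]
  is surjective.

  For $\psi\in H^0(L\otimes E_3)$ the first term on the right vanishes. The
  second is the product of $\delta_2\delta_1$ with the class of $\psi$ in
  $H^0(L)$, which is arbitrary. So the image of $\ell$ contains all sections
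  that vanish on $U=\sum m_iz_i$.

  For general $\psi$ the section $u=\ip{\varphi'}{\psi}\in H^0(L^2K)$ is
  arbitrary. Near $z_i$ we have
  $\varphi''\equiv\alpha\varphi+\beta\varphi'$ modulo $(z-z_i)^{m_i}$ with
  holomorphic $\alpha,\beta$. Therefore
  \[
    \ell(\psi)\equiv u'-\beta u\mod (z-z_i)^{m_i}.
  \]
  The right hand side takes any prescribed value for a suitable choice of $u$
  modulo $(z-z_i)^{m_i+1}$. These choices can be made at all $z_i$
  simultaneously, because $\sum(m_i+1)\leq2(d-4)<\deg(L^2K)$. Hence $\ell$ is
  surjective.
\end{proof}

\section{Prescribed Umbilics and Connectedness}\label{sec:gaudin}

This section contains the classification of rational null immersions. We first
state the results on the Gaudin model that we use.

An $\SO(5,\C)$--oper with regular singularities and trivial local monodromy is
a flat orthogonal bundle of rank five with a self--orthogonal flag $E_i$ such
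that $\nabla E_i\subset K\otimes E_{i+1}$ and
$\delta_1,\delta_2\not\equiv0$. Its type at a point is the dominant coweight
whose values on the long and the short simple root are the vanishing orders $r$
of $\delta_1$ and $m$ of $\delta_2$, see \cite[Section~2]{Fr}. Flat bundles on
$\CP^1$ are trivial. Hence \emph{the monodromy free opers on $\CP^1$ are the
$\SO(5,\C)$--orbits of full null curves.}

A coweight of $\mathfrak{so}_5$ is a weight of the dual Lie algebra
$\mathfrak g=\mathfrak{sp}_4$. Let $V_{r,m}$ be the irreducible
$\mathfrak g$--module whose highest weight is the coweight above, so that
$V_{1,0}=\C^4$ and $V_{0,1}=\C^5$. Under the isomorphism
$\mathfrak g\cong\mathfrak{so}_5$, the module $V_{0,m}$ is the space of
harmonic polynomials of degree $m$ on $\C^5$. Fix types $(r_i,m_i)$,
$i=1,\dots,k$, and put
\[
  M=(V_{r_1,m_1}\otimes\dots\otimes V_{r_k,m_k})^{\mathfrak g}.
\]
We equip $M$ with the Hermitian product induced by products on the factors that
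are invariant under a compact form of $\mathfrak g$. Let $\Omega_{ij}$ be the
Casimir tensor acting on the factors $i$ and $j$, and let
$\Conf_k\subset\C^k$ be the set of tuples $\mathbf z=(z_1,\dots,z_k)$ of
distinct points. The canonical form of an oper that is singular only at the
$z_i$ is a linear differential equation with rational coefficients. We collect
their partial fraction coefficients in a vector $\xi\in\C^N$.

\begin{The*}[\cite{FFR,Fr,FFRy,Ry}]
  There are commuting endomorphisms $S_1(\mathbf z),\dots,S_N(\mathbf z)$ of
  $M$ whose entries are regular functions on $\Conf_k$ such that:
  \begin{enumerate}[(a)]
  \item Their joint eigenvalues are precisely the vectors $\xi$ of the
    monodromy free opers of type $(r_i,m_i)$ at $z_i$ without further
    singularities.
  \item The algebra they generate contains
    $H_i(\mathbf z)=\sum_{j\neq i}\Omega_{ij}/(z_i-z_j)$ for all $i$.
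  \item For real $\mathbf z$ they are diagonal in a common orthonormal basis,
    and their joint spectrum is simple.
  \end{enumerate}
\end{The*}

The operators are constructed in \cite{FFR,Fr}. Part (a) is the main result of
\cite{Ry}, where it is also shown that $M$ has a cyclic vector. Part (c)
combines this with the fact that for real $\mathbf z$ the algebra is generated
by Hermitian operators \cite{FFRy,Ry}.

\begin{The}\label{T:count}
  The full null curves with $B=\sum r_iz_i$ and $U=\sum m_iz_i$ form at most
  $\dim M$ orbits of $\SO(5,\C)$, and at least one if $M\neq0$. There are
  exactly $\dim M$ orbits if the $z_i$ lie on a circle or are in general
  position.

  A divisor $\sum_{i=1}^km_iz_i$ of degree $n$, with distinct $z_i$ and
  $m_i\geq1$, is the umbilic divisor of a null immersion if and only if
  \begin{enumerate}[(i)]
  \item $n$ is even and $m_i\leq n/2$ for all $i$, or
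  \item $n$ is odd, $k\geq5$, and $m_i\leq(n-3)/2$ for all $i$.
  \end{enumerate}
\end{The}

\begin{proof}
  After a M\"obius transformation of $\CP^1$ the $z_i$ are finite, and real if
  they lie on a circle. The first part now follows from (a) and (c), since
  simplicity of the joint spectrum is a Zariski open condition.

  It remains to decide when $M\neq0$ if all $r_i=0$. The coordinate ring of the
  null cone $\mathcal C\subset\C^5$ is $\bigoplus_mV_{0,m}$. So $M$ is the
  space of $\SO(5,\C)$--invariant functions of multidegree $(m_1,\dots,m_k)$ on
  $\mathcal C^k$. By the first fundamental theorem \cite{We} it is spanned by
  products of the functions $\ip{x_i}{x_j}$, $i\neq j$, and of at most one
  determinant of five of the $x_i$. No such product vanishes, because
  $\mathcal C^k$ is irreducible.

  If $n$ is even there is no determinant. Then we need a multigraph without
  loops with vertex degrees $m_i$, which exists exactly in case (i). If $n$ is
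  odd there is one determinant. Then we must be able to lower five of the $m_i$
  by one so that all entries are at most $(n-5)/2$. This implies (ii).
  Conversely, given (ii), lower the five largest entries. Any other entry $m$
  satisfies $n\geq6m+1$ and hence $m\leq(n-5)/2$.
\end{proof}

With \eqref{eq:pluecker} this recovers the known fact that $\Null_d$ is
non--empty exactly for $d=4$, $d=6$, and $d\geq8$. We call these degrees
\emph{admissible}.

\begin{The}\label{T:connected}
  For every admissible $d$ the manifold $\Null_d$ is connected.
\end{The}

\begin{proof}
  By Theorem~\ref{T:count}, $\Null_4$ is a single orbit. Let $n=d-4>0$. The
  umbilic divisor defines a holomorphic map $\Null_d\to\CP^n$ whose fibers have
  dimension $10=\dim\Null_d-n$. By Remmert's open mapping theorem this map is
  open. Hence the curves whose umbilic divisor consists of $n$ distinct finite
  points are dense in $\Null_d$. It suffices to prove that the space
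  $\Null'$ of such curves, together with an ordering of these points, is
  connected.

  Let $M=((\C^5)^{\otimes n})^{\SO(5,\C)}$ and let
  $X\subset\Conf_n\times\C^N$ be the closed subvariety of joint eigenvalues of
  the $S_a(\mathbf z)$. By (a), assigning to a curve its oper defines a
  surjection $\Null'\to X$. Its fibers are $\SO(5,\C)$--orbits and hence
  connected. It has continuous local sections: solve the differential equation
  of the oper with fixed initial values on a disc that avoids the $z_i$, and
  apply \eqref{eq:germ}. A decomposition of $\Null'$ into two disjoint open
  sets would therefore induce one of $X$, which is excluded by
  Lemma~\ref{L:spectrum} below.
\end{proof}

\begin{Lem}\label{L:spectrum}
  The variety $X$ is connected.
\end{Lem}

\begin{proof}
  The connected components of $X$ are Zariski closed. Suppose $X$ is the
  disjoint union of closed subvarieties $X_0$ and $X_1$. Since
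  $\Conf_n\times\C^N$ is affine, it carries a regular function $u$ that equals
  $0$ on $X_0$ and $1$ on $X_1$. Choose a polynomial $p(t)$ that is congruent
  to $0$ modulo $t^{\dim M}$ and to $1$ modulo $(t-1)^{\dim M}$. Then
  \[
    P(\mathbf z)=p\big(u(\mathbf z,S_1(\mathbf z),\dots,S_N(\mathbf z))\big)
  \]
  is the projection onto the generalized eigenspaces that belong to $X_1$,
  along those that belong to $X_0$. Its entries are rational functions on
  $\C^n$ with poles at most along the hyperplanes $z_i=z_j$.

  For real $\mathbf z$ the projection $P(\mathbf z)$ is orthogonal by (c), so
  its entries are bounded on $\Conf_n\cap\,\R^n$. A rational function with a
  pole along $z_i=z_j$ is unbounded on the real points near a general real
  point of that hyperplane. Thus the entries of $P$ are polynomials. Being
  bounded on $\R^n$, they are constant.

  By (b) the constant projection $P$ commutes with $H_i(\mathbf z)$ for all
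  $\mathbf z$, and hence with every $\Omega_{ij}$. The Casimir tensor has three
  distinct eigenvalues, proportional to $1,-1,-4$, on the summands of
  $\C^5\otimes\C^5=S^2_0\oplus\Lambda^2\oplus\C$. So the transposition and the
  contraction of the factors $i,j$ are polynomials in $\Omega_{ij}$. By
  Brauer's theorem \cite{We}, transpositions and contractions generate the
  commutant of $\Or(5,\C)$ on $(\C^5)^{\otimes n}$. Because
  $\Or(5,\C)=\SO(5,\C)\times\{\pm1\}$, the space $M$ is the isotypic component
  of the character $\det^n$. It is therefore irreducible under this commutant.
  Consequently $P=0$ or $P=1$, that is, $X_1$ or $X_0$ is empty.
\end{proof}

\section{Willmore Spheres}\label{sec:willmore}

In this section we describe the critical set of the Willmore energy on immersed
spheres and its boundary.

Write $\Qthree=\{[e,\psi,h]\mid\psi\cdot\psi=eh\}$ with $\psi\in\C^3$, and
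identify $\phi\in\C^3$ with $[1,\phi,\phi\cdot\phi]$. The map
$\Re\colon\C^3\to\R^3$ extends to the real analytic map
\[
  \Pi[e,\psi,h]=\big[\,|e|^2,\ \Re(\psi\bar e),\
  \tfrac12(|\psi|^2+\Re(h\bar e))\,\big]
\]
from $\Qthree\setminus\{[0,0,1]\}$ to
$S^3=\{[s,y,t]\mid|y|^2=st\}=\R^3\cup\{\infty\}$.

Let $\Will_d$, $d>1$, be the space of conformal Willmore immersions
$\CP^1\to S^3$ of energy $4\pi d$ with the $C^\infty$--topology. By
\cite{Br84,Br88}, the mean curvature spheres of $f\in\Will_d$ have a unique
common point $p(f)$. The $f$ with $p(f)=\infty$ are precisely the maps
$\Pi\circ\Phi$ with $\Phi$ in the set $\Null_d^{\,t}\subset\Null_d$ of curves
transversal to $\{e=0\}$. Such an $f$ determines $\Phi$ up to a translation by
$i\R^3$.

\begin{The}\label{T:willmore}
  For admissible $d$ the space $\Will_d$ is a connected manifold of real
  dimension $2d+12$. Every Jacobi field of the Willmore energy at
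  $f\in\Will_d$ is the normal part of a tangent vector to $\Will_d$. In
  particular, the nullity of $f$ is $2d+6$.
\end{The}

\begin{proof}
  The set $\Null_d^{\,t}$ is Zariski open in $\Null_d$. It is not empty, since
  a general translate of a curve is transversal to $\{e=0\}$. By
  Theorems~\ref{T:smooth} and~\ref{T:connected} it is a connected manifold. The
  point $p(f)$ depends smoothly on a finite jet of $f$ at a non--umbilic point.
  Together with \eqref{eq:germ} this shows that $p\colon\Will_d\to S^3$ is a
  fiber bundle with fiber $\Null_d^{\,t}/i\R^3$, and that a non--zero tangent
  vector of this bundle induces a non--zero variation of $f$. The first claim
  follows. The last claim follows from the second, because the conformal vector
  fields on $\CP^1$ form a space of dimension $6$.

  Let $f_t$ be a variation of $f$ whose normal velocity is a Jacobi field.
  After reparametrization all $f_t$ are conformal. A dot denotes the derivative
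  at $t=0$. We use the following facts from \cite[Section~6]{BP}, valid away
  from umbilics. Let $\kappa$ and $c$ be the conformal Hopf differential and
  the Schwarzian derivative, $\gamma$ the conformal Gauss map,
  $f^\sharp=[\psi^\sharp]$ its second envelope, and $q\,dz^4$ Bryant's quartic
  differential. With $\lambda=\bar\kappa^{-1}\bar\kappa_{zz}+\frac c2$ one has
  \[
    q_{\bar z}=\kappa^2\bar\lambda_z,\qquad
    \psi^\sharp_z\equiv\lambda\bar\kappa\gamma_z+\kappa^{-1}q\gamma_{\bar z}
    \mod\psi^\sharp.
  \]
  The Willmore equation is $\lambda=0$, see \cite{BPP}. Thus
  $\lambda=\dot\lambda=0$ at $t=0$. The immersion $f$ has finitely many
  umbilics, so the smooth differentials $q\,dz^4$ and $\dot q\,dz^4$ are
  holomorphic on $\CP^1$ and vanish. Hence $f^\sharp_t$ is a constant map to
  first order in $t$. Composing with M\"obius transformations we arrange
  $f_t^\sharp=\infty+O(t^2)$. Then the Euclidean mean curvature of $f_t$ is
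  $O(t^2)$. So $f=\Re\phi$ for a null curve $\phi$ with simple poles, and
  $\dot f$ is a harmonic map into $\R^3$ away from these poles.

  Let $z=0$ be a pole, $\phi=a/z+O(1)$, and let $\nu$ be the limit normal.
  Write $f_t=y_t/|y_t|^2$ with $y_t$ smooth and $y=y_0$ a conformal immersion
  with $y(0)=0$. Then
  \begin{equation}\label{eq:inversion}
    \dot f=\frac{\dot y}{|y|^2}-\frac{2(y\cdot\dot y)\,y}{|y|^4}=O(|z|^{-2}).
  \end{equation}
  Along rays this has an asymptotic expansion in powers of $|z|$, so the
  harmonic map $\dot f$ has no logarithmic term. Hence $\dot f=\Re\dot\phi$ for
  a rational map $\dot\phi=a_2z^{-2}+a_1z^{-1}+O(1)$. Conformality of $f_t$
  gives $\phi'\cdot\dot\phi'=0$, and therefore $a\cdot a_2=a\cdot a_1=0$.

  Since $y\cdot\nu=O(|z|^2)$, equation \eqref{eq:inversion} yields
  $\dot f\cdot\nu=C|z|^{-2}+O(|z|^{-1})$ with a constant $C$. Comparison with
  $\Re((a_2\cdot\nu)z^{-2})$ shows $a_2\cdot\nu=0$. As $a^\perp$ is spanned by
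  $a$ and $\nu$, we get $a_2=\beta a$ with $\beta\in\C$. Thus
  $\eta=\dot\phi+\beta\phi'$ has at most a simple pole, with residue
  $a_1\perp a$. The variation that $\eta$ induces on the lift
  $(z,z\phi,z\phi\cdot\phi)$ is $(0,z\eta,2z\phi\cdot\eta)$, which is
  holomorphic at $z=0$. The field $\beta\phi'$ is tangent to $\Phi$ and extends
  as well. So $\dot\phi$ is a holomorphic section of $\Phi^*T\Qthree$ that
  satisfies the linearized null condition. By Theorem~\ref{T:smooth} it is
  tangent to $\Null_d$.
\end{proof}

For the next theorem recall the spinor representation \cite{KS}. The
differential of a rational null curve $\phi$ in $\C^3$ has even order at every
point if and only if
\begin{equation}\label{eq:spinor}
  \phi'=\big(s_1^2-s_2^2,\ i(s_1^2+s_2^2),\ 2s_1s_2\big)
\end{equation}
for a rational map $s=(s_1,s_2)$. Geometrically, all branch points and ends of
$\Re\phi$ then have odd multiplicity. We call such curves \emph{even}.

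\begin{The}\label{T:limits}
  Let $f$ be a conformal immersion of a finitely punctured $\CP^1$ into $S^3$
  that is not totally umbilic. The following are equivalent.
  \begin{enumerate}[(i)]
  \item There is a sequence of conformal Willmore immersions of $\CP^1$ with
    bounded energy that converges to $f$ in $C^\infty_{\mathrm{loc}}$ away from
    a finite set.
  \item In a suitable stereographic projection, $f=\Re\phi$ for an even
    rational null curve $\phi$.
  \end{enumerate}
\end{The}

\begin{proof}
  Assume (i). After passing to a subsequence and applying a convergent sequence
  of rotations of $S^3$, the members of the sequence are $\Re\phi_j$, where the
  $\phi_j$ are immersed and have a bounded number of poles, all simple. Their
  spinors are rational of bounded degree. With suitable signs they converge on
  a small disc. So a subsequence converges to a rational spinor $s$, locally
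  uniformly away from a finite set. The 1--form that $s$ defines by
  \eqref{eq:spinor} has no residues, being a limit of exact forms. A suitable
  primitive $\phi$ satisfies $f=\Re\phi$.

  Assume (ii). The curve $\Phi$ in $\Qthree$ defined by $\phi$ is full. Let $d$
  be its degree. By Lemma~\ref{L:dense} below and the density of
  $\Null_d^{\,t}$ in $\Null_d$, it is a limit of curves
  $\Phi_j\in\Null_d^{\,t}$. Then $\Pi\circ\Phi_j\to f$ away from the poles of
  $\phi$.
\end{proof}

\begin{Lem}\label{L:dense}
  Every full even null curve of degree $d$ is a limit of curves in $\Null_d$.
\end{Lem}

\begin{proof}
  Evenness is preserved by translations and complex similarities. If $\C^3$ is
  identified with the traceless $2\times2$ matrices, the inversion
  $\phi\mapsto\phi^{-1}$ replaces $s$ by a constant multiple of $\phi^{-1}s$.
  So evenness is invariant under $\SO(5,\C)$. In particular, all coefficients
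  of the branch divisor of an even curve are even.

  After applying a general element of $\SO(5,\C)$ we may assume that $\phi$ has
  $d$ simple poles $p_1,\dots,p_d\in\C$ and no others. Then
  $s=\sum a_i/(z-p_i)$, where the $a_i\neq0$ are the rows of a $d\times2$
  matrix $a$ of rank two. The absence of residues in \eqref{eq:spinor} means
  \[
    A(p)a=0,\qquad\text{where}\quad A_{ij}=(p_i-p_j)^{-1},\quad A_{ii}=0.
  \]
  Because $A$ is skew, $A(p)a$ always lies in the $(2d-3)$--dimensional space
  of matrices $y$ for which $a^ty$ is skew. Hence the set of solutions $(p,a)$
  has local dimension at least $3d-(2d-3)=d+3$. Adding the constants of
  integration, we see that every neighborhood of the given curve contains a
  family of full even curves of degree $d$ of dimension at least $d+6$.

  If an even curve is not immersed, then $B+U$ is supported on at most $d-5$
  points by \eqref{eq:pluecker}. By Theorem~\ref{T:count} these curves form a
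  set of dimension at most $(d-5)+10<d+6$. So the family contains immersions.
\end{proof}

\section{Bryant Spheres and Their Ends}\label{sec:bryant}

We finally classify the Bryant spheres with smooth ends. Now write
$\Qthree=\{[Y,e]\mid\det Y=e^2\}$ with $2\times2$ matrices $Y$, and put
$F=Y/e$ for $\Phi=[Y,e]$. The associated Bryant surface is the composition of
$\Phi$ with the real analytic map $[Y,e]\mapsto[Y\bar Y^t,|e|^2]$ from
$\Qthree$ to the closure of hyperbolic space in $S^3$. We use the following
results of \cite[Sections~3 and~5]{BP}.
\begin{itemize}
\item Bryant spheres with smooth ends correspond, up to right multiplication by
  $\SU(2)$, to the rational null immersions $F$ into $\SL(2,\C)$ for which all
  poles of $dF\,F^{-1}$ have order two. The ends are the poles of $F$.
\item Equivalently, $\Phi$ and its composition with the map above are
  immersions of $\CP^1$. This holds for every null immersion $\Phi$ that is
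  transversal to $\{e=0\}$.
\item The Willmore energy is $4\pi\deg\Phi$.
\item The hyperbolic Gauss map is immersed at every smooth end at which $F$ has
  a multiple pole.
\end{itemize}
Let $\Bry_d\subset\Null_d$ be the set of curves that represent Bryant spheres
with smooth ends. It is open and contains a non--empty Zariski open set. So
Theorems~\ref{T:smooth} and~\ref{T:connected} imply:

\begin{Cor}
  For admissible $d$, the conformally parametrized Bryant spheres with smooth
  ends and Willmore energy $4\pi d$ form the connected manifold
  $\Bry_d/\SU(2)$ of real dimension $2d+9$.
\end{Cor}

\begin{Def}
  The \emph{order} of a smooth end is the pole order of $F$. The \emph{type} of
  a Bryant sphere with smooth ends is the unordered list of the orders of its
  ends.
\end{Def}

\begin{The}\label{T:ends}
  Let $n_1,\dots,n_k$ be positive integers with sum $d>1$. A Bryant sphere with
  smooth ends of type $(n_1,\dots,n_k)$ exists if and only if
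  \begin{enumerate}[(i)]
  \item $d\geq4$ is even and $n_i\leq d/2$ for all $i$, or
  \item $d\geq9$ is odd and $n_i\leq(d-3)/2$ for all $i$.
  \end{enumerate}
  In this case the ends can be prescribed at $k$ general points of $\CP^1$. For
  any given ends and orders there are only finitely many $F$, up to left and
  right multiplication by $\SL(2,\C)$.
\end{The}

The proof uses the Hopf differential $Q$, the hyperbolic Gauss map $G$, and the
secondary Gauss map $g$. They satisfy
\begin{equation}\label{eq:bryant}
  dF\,F^{-1}=\begin{pmatrix}G&-G^2\\1&-G\end{pmatrix}\frac{Q}{dG},
  \qquad S(g)-S(G)=2Q,
\end{equation}
where $S$ is the Schwarzian derivative and $g$ is the hyperbolic Gauss map of
$F^{-1}$, see \cite{UY,RUY}. The first equation gives
$\det F''\,dz^4=-Q^2$. Rescaling a lift $\varphi$ by a function multiplies
$\ip{\varphi''}{\varphi''}$ by its square. So \eqref{eq:pluecker} yields
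\begin{equation}\label{eq:hopf}
  U=\Div Q+\Div e\qquad\text{for }\Phi\in\Null_d.
\end{equation}

\begin{proof}
  Suppose the sphere exists. Then $d$ is admissible. At an end of order
  $n_i\geq2$ the map $G$ is immersed, so $Q$ has a double pole by
  \eqref{eq:bryant}. By \eqref{eq:hopf} the end has multiplicity $n_i-2$ in
  $U$. Since $\deg U=d-4$, Theorem~\ref{T:count} gives (i) or (ii).

  For the converse we use Lemma~\ref{L:open} below, which also contains the
  finiteness statement. If a divisor is the pole divisor of a curve in the open
  set $\Bry_d$, then by that lemma so is every nearby divisor. This has two
  consequences. First, \emph{if a type occurs, then so does every type obtained
  by splitting its entries into sums.} Second, the possible positions of the
  ends for a type that occurs form a non--empty open set. This set is
  constructible and hence contains a non--empty Zariski open set.

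  Starting from a list as in (i) or (ii), merge the two smallest entries as
  long as the bound on the entries is preserved. It suffices to realize the
  final list $n_1\leq\dots\leq n_k$.

  If $d$ is even, then $k\leq3$. If $n_k=d/2$, the list is $(d/2,d/2)$ or is
  obtained from it by splitting. That is the type of a catenoid cousin with
  smooth ends \cite[Section~3]{BP}. Otherwise $k=3$ and $n_1+n_2\geq n_3+2$, so
  Lemma~\ref{L:three} applies.

  If $d$ is odd, then $k\geq3$. For $k=3$ we have $n_1+n_2\geq n_3+3$, and
  Lemma~\ref{L:three} applies again. For $k\geq4$ we have
  $n_3+n_4\geq n_1+n_2\geq(d-1)/2$ and $n_2\geq(d-1)/4\geq2$. This forces $k=4$
  and $n_3+n_4=n_1+n_2+1\geq5$. So Lemma~\ref{L:four} applies.
\end{proof}

\begin{Lem}\label{L:open}
  Each fiber of the map $\Null_d\to\CP^d$, $\Phi\mapsto\Div e$, is a finite
  union of orbits of $\SL(2,\C)\times\SL(2,\C)$. The map is open.
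\end{Lem}

\begin{proof}
  Fix a divisor $D$. As $\Phi$ varies in the fiber over $D$, the differentials
  $Q^2=-\det F''dz^4$ form a constructible subset $Z$ of the finite dimensional
  space $H^0(K^4(2D))$. We claim that $Z$ is bounded.

  The maps $G$ and $g$ are non--constant rational functions of bounded degree.
  The Schwarzian derivative of a quotient $u/v$ of polynomials depends only on
  the plane spanned by $u$ and $v$. It does so continuously away from the zeros
  of the Wronskian $u'v-uv'$. Since the Grassmannian of such planes is compact,
  every sequence in the fiber has a subsequence along which $S(G)$ and $S(g)$
  converge uniformly on some disc. By \eqref{eq:bryant} so does $Q$, and the
  claim follows.

  A bounded constructible set is finite. By \eqref{eq:hopf}, only finitely many
  umbilic divisors occur in the fiber. By Theorem~\ref{T:count} the fiber thus
  meets only finitely many orbits of $\SO(5,\C)$. A full curve spans $\CP^4$,
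  so a transformation that relates two curves of the fiber preserves the
  hyperplane $\{e=0\}$. The stabilizer of this hyperplane contains the image of
  $\SL(2,\C)\times\SL(2,\C)$ with index two. This proves the first statement.
  In particular the fibers have dimension $6=\dim\Null_d-d$, and Remmert's
  theorem shows that the map is open.
\end{proof}

The surfaces in the next lemma belong to the known families of trinoids,
cf.~\cite{BPS,RUY}. We include a direct proof of the form we need.

\begin{Lem}\label{L:three}
  If $n_i+n_j\geq n_l+2$ whenever $\{i,j,l\}=\{1,2,3\}$, then the type
  $(n_1,n_2,n_3)$ occurs.
\end{Lem}

\begin{proof}
  The assumption implies $n_i\geq2$. Fix three points $p_i$. Let $Q$ be the
  quadratic differential whose only poles are double poles at the $p_i$ with
  leading coefficients $-n_i(n_i-1)$. The numbers
  $\sqrt{n_i(n_i-1)}\in(n_i-1,n_i)$ satisfy the strict triangle inequalities.
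  By Heron's formula the discriminant of $Q$ is therefore non--zero, i.e., $Q$
  has two simple zeros. Let $G$ be a map of degree two that is branched at
  these zeros. The right hand side $\omega$ of the first equation in
  \eqref{eq:bryant} is then a nilpotent 1--form without zeros whose only poles
  are double poles at the $p_i$.

  Consider the equation $dv=\omega v$ near $p_i$. After a constant conjugation
  we may assume $G(p_i)=0$ and use $G$ as a coordinate. The function
  $u=v_1-Gv_2$ satisfies $u'=-v_2$ and $u''+(Q/dG^2)u=0$. The latter equation
  has the exponents $n_i$ and $1-n_i$. So the local monodromy is unipotent, and
  a single valued solution $v\neq0$ has order $n_i-1$ or $-n_i$ at $p_i$. The
  order $-n_i$ occurs if and only if the local monodromy is trivial.

  The product of the three local monodromies is the identity. Suppose they are
  not all trivial. Then at least two are non--trivial, say those at $p_i$ and
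  $p_j$. Two unipotent elements of $\SL(2,\C)$ with unipotent product have a
  common fixed vector. So there is a rational solution $v\neq0$. It has zeros
  of total order $n_i+n_j-2\geq n_l$ at $p_i,p_j$ and a single pole of order at
  most $n_l$. Hence $v$ is a scalar function times a constant vector. Because
  $\omega$ is nilpotent, the function is constant. This contradicts $v(p_i)=0$.

  Thus $dF=\omega F$ has a rational solution in $\SL(2,\C)$. It is a null
  immersion with poles of order $n_i$ at the $p_i$.
\end{proof}

\begin{Lem}\label{L:four}
  If $n_3+n_4=n_1+n_2+1$, $n_3\geq2$, and $n_4\geq3$, then the type
  $(n_1,n_2,n_3,n_4)$ occurs.
\end{Lem}

\begin{proof}
  Put $r=n_3-1\geq1$ and
  \[
    \chi=z^{-r}(1+z)^{n_1}(1+xz)^{n_2}=z^{-r}\sum_{j=0}^{r+n_4}c_j(x)z^j.
  \]
  The residue of $(\chi')^2dz$ at zero is
  \[
    R(x)=-\sum_{i+j=2r+1}(i-r)(i-r-1)\,c_i(x)c_j(x).
  \]
  Every summand is a polynomial with non--negative coefficients. One of them is
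  $2c_{r-1}c_{r+2}$, which contains at least two monomials because
  $0<r+2<r+n_4$. Hence $R(1)\neq0$ and $R$ is not a monomial. So $R$ has a root
  $x\neq0,1$. For this $x$ there is a rational function $\alpha$ with
  $\alpha'=-(\chi')^2$. With $w=\chi'/\chi$ one computes that
  \[
    F=\frac1\chi\begin{pmatrix}1&\alpha\\z&z\alpha+\chi^2\end{pmatrix}
    \qquad\text{satisfies}\qquad
    F'F^{-1}=\begin{pmatrix}-w\\1-zw\end{pmatrix}
    \begin{pmatrix}1-zw&w\end{pmatrix}
  \]
  and $\det F=1$. So $dF\,F^{-1}$ is nilpotent and has no zeros. Its poles are
  $-1$, $-1/x$, $0$, and $\infty$. All of them are double, the last one because
  $zw\to n_4\neq1$.

  At the zeros of $\chi$ the map $F$ has poles of orders $n_1$ and $n_2$. At
  zero, $\alpha$ has a pole of order $2r+1$, so $F$ has a pole of order
  $r+1=n_3$. At infinity $\chi\sim Cz^{n_4}$. The entry $z\alpha/\chi+\chi$ has
  the leading term $-C\frac{(n_4-1)^2}{2n_4-1}z^{n_4}$, and the other entries
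  grow more slowly. So the pole at infinity has order $n_4$.
\end{proof}

\begin{Rem}
  For $d=9$, Theorem~\ref{T:ends} says that a type occurs if and only if its
  entries are at most $3$. All these types arise by splitting from $(3,3,3)$
  and $(2,2,2,3)$. By \eqref{eq:hopf}, the umbilic divisor of the trinoid of
  type $(3,3,3)$ consists of its three ends and the two zeros of its Hopf
  differential. By Theorem~\ref{T:count} its null curve is, up to
  $\SO(5,\C)$, the only null immersion with this umbilic divisor.
\end{Rem}

\end{document}
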